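\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\overline}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Eisenstein cocycles and the Sczech--Colmez formula over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergeron, Charollois and Garc\'ia proved the formula conjectured by Sczech and Colmez for the critical Hecke $L$-values of an extension of an imaginary quadratic field. They left open whether it extends to an arbitrary CM field $k$. We show that it does, once the elliptic curve is replaced by a curve in a CM abelian variety. For every finite extension $L/k$ and every CM type we write down one meromorphic theta function, a signed sum of generalised Dedekind sums, whose Taylor coefficients at torsion points give the critical values for all conductors and all weights. We also prove that the literal extension, in terms of products of Kronecker--Eisenstein series of $k$, is false whenever $[k:\Q]>2$ and $L\neq k$.
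\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The critical Hecke $L$-values of an imaginary quadratic field $k$ have a classical generating function. Let $\theta$ be the reduced theta function of an elliptic curve, with $\theta'(0)=1$. Up to an exponential factor, the Taylor coefficients of Kronecker's function
\begin{equation}\label{kron}
\frac{\theta(z+w)}{\theta(z)\theta(w)}
\end{equation}
at pairs of torsion points are Kronecker--Eisenstein series. When the curve has complex multiplication by $k$, these are partial $L$-values of $k$; see \cite[VIII]{Weil} and \cite[Theorem 1]{BK}.

For an extension $L/k$ of degree $N$, Sczech and Colmez \cite{Colmez} predicted that the critical values are explicit polynomials of degree $N$ in the same series. This was proved in \cite[Theorem 1.2]{BCG}, by evaluating a cocycle made of elliptic Dedekind sums on the units of $L$. Totally imaginary fields have critical Hecke characters as soon as they contain a CM field, and the introduction of \cite{BCG} ends by raising the question of a formula over an arbitrary CM field $k$.

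Our answer has two parts. A formula by Dedekind sums exists for every $k$, provided that \eqref{kron} is replaced by its analogue on a curve of higher genus. A formula by products of Kronecker--Eisenstein series of $k$ does not exist if $[k:\Q]>2$ and $N>1$.

\subsection{An Eisenstein cocycle for abelian varieties}\label{ss:cocycle}
Let $V=\C^g$. Put $z\cdot w=\sum z_lw_l$ and
$$\langle z,w\rangle=\exp(z\cdot\bar w-\bar z\cdot w).$$
Let $A=V/\Lambda$ be an abelian variety and let $\Lambda^\vee$ be the lattice dual to $\Lambda$ for this pairing. Then $B=V/\Lambda^\vee$ is the dual abelian variety. An element $\gamma$ of $\Gamma=\mathrm{Aut}(A)\subset\mathrm{GL}_g(\C)$ acts on $B$ by $\gamma^*={}^t\bar\gamma$.

Let $C$ be a smooth projective curve with a point $o$, and let $\iota:C\to B$ be a non-constant map with $\iota(o)=0$. Write $J=\C^h/\Lambda_J$ for the Jacobian of $C$, $H$ for its Riemann form, and $\xi$ for the Abel--Jacobi map based at $o$. The same letters $\iota,\xi$ denote the lifts to the universal cover of $C$ that vanish at a fixed point above $o$. We have $\iota=I\circ\xi$ with $I:\C^h\to V$ linear, and we define a linear map $\iota^\vee:V\to\C^h$ by
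$$\pi H(\iota^\vee z,v)=z\cdot\ov{Iv}.$$
Let $\vartheta$ be a reduced theta function whose divisor is a translate of the theta divisor passing through $0$, and let $\omega$ be the holomorphic form $d\vartheta_0\circ d\xi$ on $C$. We call $(C,o,\iota,\vartheta)$ a \emph{Kronecker datum} if $\omega(o)\neq0$ and $\vartheta\circ\iota^\vee\not\equiv0$. Its \emph{Kronecker form} is the $1$-form on $C$
\begin{equation}\label{eta}
\eta(P,z)=e^{-z\cdot\ov{\iota(P)}}\ \frac{\vartheta(\xi(P)+\iota^\vee z)}{\vartheta(\xi(P))\,\vartheta(\iota^\vee z)}\ \omega(P).
\end{equation}

For $\gamma_1,\dots,\gamma_g\in\Gamma$ consider the map
$$s:C^g\to B,\qquad s(P_1,\dots,P_g)=\gamma_1^*\iota(P_1)+\dots+\gamma_g^*\iota(P_g).$$
If $s$ is surjective and $w$ is a regular value, we define the generalised Dedekind sum
\begin{equation}\label{ded}
D(\gamma_1,\dots,\gamma_g)(z,w)=\frac{\pi^g\,e^{z\cdot\bar w}}{\vol(A)}\sum_{s(P_1,\dots,P_g)=w}\frac{\eta(P_1,\gamma_1z)\cdots\eta(P_g,\gamma_gz)}{\det\bigl(\gamma_1^*d\iota(P_1),\dots,\gamma_g^*d\iota(P_g)\bigr)}.
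\end{equation}
This is a finite sum of numbers. If $s$ is not surjective we put $D(\gamma_1,\dots,\gamma_g)=0$.

\begin{theorem}\label{T1}
Each $D=D(\gamma_1,\dots,\gamma_g)$ extends to a meromorphic function on $V\times V$ and is a section of the Poincar\'e bundle:
$$D(z+\lambda,w+\mu)=e^{\bar\lambda\cdot w+z\cdot\bar\mu+\lambda\cdot\bar\mu}D(z,w)\qquad(\lambda\in\Lambda,\ \mu\in\Lambda^\vee).$$
It is holomorphic at $(z,w)$ if no $\vartheta(\iota^\vee\gamma_iz)$ vanishes and $w$ lies in no sum of $g-1$ of the curves $\gamma_i^*\iota(C)$. These functions form a homogeneous $(g-1)$-cocycle on $\Gamma$:
\begin{gather*}
D(\gamma_1\gamma,\dots,\gamma_g\gamma)(z,w)=\det\gamma\cdot D(\gamma_1,\dots,\gamma_g)(\gamma z,(\gamma^*)^{-1}w),\\
\sum_{i=0}^g(-1)^iD(\gamma_0,\dots,\widehat{\gamma_i},\dots,\gamma_g)=0.
\end{gather*}
\end{theorem}

\subsection{Application to critical values of Hecke $L$-functions}\label{ss:L}
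Let $k$ be a CM field of degree $2d$ with a CM type $\Phi_k$. Let $L/k$ have degree $N\geq1$, and put $g=Nd$. The embeddings $\tau_1,\dots,\tau_g$ of $L$ above $\Phi_k$ identify $L$ with a subring of $V=\C^g$. We take for $\Lambda$ a fractional ideal of $L$. Then $A$ is an abelian variety on which $c\in\cO_L$ acts by $c$, and $c$ acts on $B$ by $\bar c$.

Fix a torsion-free subgroup $U\subset\cO_L^\times$ of finite index whose norms to $k$ are real and totally positive. Choose a basis $u_1,\dots,u_{g-1}$ of $U$ with
\begin{equation}\label{orient}
\det\bigl(\one,\log|u_1|,\dots,\log|u_{g-1}|\bigr)>0,
\end{equation}
where $\one=(1,\dots,1)$ and $\log|u|=(\log|\tau_lu|)_l$. Our generating function is
\begin{equation}\label{Theta}
\Theta=\sum_{\sigma\in\mathfrak S_{g-1}}\sgn(\sigma)\,D\bigl(1,\,u_{\sigma(1)},\,u_{\sigma(1)}u_{\sigma(2)},\,\dots,\,u_{\sigma(1)}\cdots u_{\sigma(g-1)}\bigr).
\end{equation}

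A \emph{weight} is a pair $a,b\in\N^g$ such that $a_l$ and $b_l$ depend only on $\tau_l|_k$, and $a_l-b_l$ is independent of $l$. If $k$ is the maximal CM subfield of $L$, the characters $x\mapsto\bar x^b/x^{a+\one}$, for varying $\Phi_k$, are exactly the critical infinity types \cite[\S1.1]{KS}. A \emph{test function} is a function $\varphi:L\to\C$ that is supported on a fractional ideal and periodic under a fractional ideal. If $\varphi$ is $U$-invariant, put
$$\zeta^{a,b}(\varphi,s)=\sum_{x\in U\backslash L^\times}\varphi(x)\,\frac{\bar x^{\,b}}{x^{a+\one}}\,|x^{\one}|^{-2s}\qquad(\mathrm{Re}(s)\gg0).$$
By Hecke's theory this continues meromorphically, and it is regular at $s=0$.

For $z_0\in L$ and $w_0\in\Q\Lambda^\vee$, let $\varphi_{z_0,w_0}(x)$ be $\langle x,w_0\rangle$ on $z_0+\Lambda$ and $0$ elsewhere. Define
\begin{align*}
\Theta_{z_0,w_0}(z,w)&=e^{-\bar z_0\cdot(w_0+w)-z\cdot\bar w_0}\,\Theta(z_0+z,w_0+w),\\
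\Theta^{a,b}(z_0,w_0)&=\frac{(-1)^{|a|+|b|}}{a!}\,\partial_z^a\partial_w^b\Theta_{z_0,w_0}(0,0).
\end{align*}

\begin{theorem}\label{T2}
There is a Kronecker datum defined over $\ov\Q$ with the following properties.
\begin{enumerate}
\item The function $\Theta$ is holomorphic at every pair of non-zero torsion points of $A$ and $B$. At such a pair each term of \eqref{Theta} is given by the finite sum \eqref{ded}, with $P_i\in C(\ov\Q)\smallsetminus\{o\}$.
\item For every weight $(a,b)$ and every $U$-invariant finite sum $\varphi=\sum_ic_i\varphi_{z_i,w_i}$ with $z_i\notin\Lambda$ and $w_i\notin\Lambda^\vee$, we have
$$\zeta^{a,b}(\varphi,0)=\sum_ic_i\,\Theta^{a,b}(z_i,w_i).$$
\end{enumerate}
\end{theorem}

The function $\Theta$ depends neither on the weight nor on the conductor. By (1), the right-hand side is a polynomial of degree $g$ in Taylor coefficients of the Kronecker form at algebraic points of $C$. The conditions on $z_i$ and $w_i$ exclude no $L$-value.

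\begin{corollary}\label{C}
Let $\varphi$ be a $U$-invariant $\Lambda$-periodic test function with $\varphi(0)=0$. If $c\in\cO_L\smallsetminus\{0\}$ satisfies $(c-1)\operatorname{supp}\varphi\subset\Lambda$, then
$$\Bigl(\frac{\bar c^{\,b+\one}}{c^{a}}-1\Bigr)\zeta^{a,b}(\varphi,0)=\sum_{z_0\in L/\Lambda}\ \sum_{\substack{w_0\in\bar c^{-1}\Lambda^\vee/\Lambda^\vee\\ w_0\neq0}}\varphi(z_0)\,\langle cz_0,w_0\rangle^{-1}\,\Theta^{a,b}(z_0,w_0).$$
For every Hecke character $\chi$ of $L$ of infinity type $\bar x^b/x^{a+\one}$, the value $L(\chi,0)$ is a finite linear combination of the numbers $\Theta^{a,b}(z_0,w_0)$, with explicit algebraic coefficients.
\end{corollary}

\subsection{Products of Kronecker--Eisenstein series}\label{ss:nogo}
For $d=1$ one can take for $C$ an elliptic curve. One may therefore hope for a formula that, for any $d$, involves only the Kronecker--Eisenstein series of $k$. It is enough to examine the weights $(n\one,0)$. Put
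$$e_L(\varphi,n)=n!^{\,g}\,\zeta^{n\one,0}(\varphi,0),$$
and define $e_k(\psi,m)$ in the same way for a test function $\psi$ on $k$. Any group $U$ as above that fixes the test function may be used, since changing it multiplies the sequence by a constant. The $e_k(\psi,m)$ are CM values of Hilbert Eisenstein series. For $d=1$ and $\psi(0)=0$ they are combinations of the series $K^{m,0}$ of \cite{BCG} at non-zero torsion points.

For $r\geq1$, $\beta\in(L^\times)^r$ and $\sigma\in\Phi_k$, consider the norm form
$$Q_\sigma(X)=\prod_{\tau_l|_k=\sigma}\bigl(\tau_l(\beta_1)X_1+\dots+\tau_l(\beta_r)X_r\bigr).$$
For $m\in\N^r$ let $c(\beta;n,m)$ be the product over $\sigma$ of the coefficients of $X^m$ in $Q_\sigma^n$. Given test functions $\psi=(\psi_1,\dots,\psi_r)$ on $k$, set
\begin{equation}\label{Kseq}
K(\beta,\psi;n)=\sum_{m\in\N^r}c(\beta;n,m)\,e_k(\psi_1,m_1)\cdots e_k(\psi_r,m_r).
\end{equation}
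This is the direct analogue of a Dedekind sum of \cite{BCG}. Up to sign, one obtains it by applying $(\partial_1\cdots\partial_g)^n$ to $\prod_{j,\sigma}\sigma(y_j)^{-1}$, where $y_j=\mathrm{Tr}_{L/k}(\beta_jx)$, and summing each $y_j$ against $\psi_j$ modulo the units of $k$. Only the monomials invariant under these units survive.

Let $\mathcal E$ be the $\C$-span of the sequences $\delta^ne_L(\varphi,n)$ and $\mathcal K$ that of the sequences $\delta^nK(\beta,\psi;n)$. Here $\delta\in\C^\times$, and all test functions are required to vanish at $0$. For $d=1$, the case $q=0$ of \cite[Theorem 1.2]{BCG} shows that the smoothed partial zeta values belong to $\mathcal E\cap\mathcal K$.

\begin{theorem}\label{T3}
Assume $d\geq2$ and $N\geq2$. If an element of $\mathcal E$ agrees with an element of $\mathcal K$ for all large $n$, then it vanishes for all $n\geq2$.
\end{theorem}

For example, let $\chi$ have infinity type $x^{-\one}$ and modulus $\mathfrak f\neq\cO_L$. The sequence $n!^gL_{\mathfrak f}(\chi^{n+1},0)$ lies in $\mathcal E$, with or without the smoothing factors of \cite{BCG}. Its terms with $n\geq2$ are convergent Euler products, so it has no expression by the sums \eqref{Kseq}. Restricting $n$ to an arithmetic progression does not help, because $\mathcal E$ and $\mathcal K$ are stable under multiplication by periodic sequences.

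\subsection*{Relation to other works}
For arbitrary $L/k$, algebraicity, integrality and $p$-adic interpolation of the critical values are due to Kings and Sprang \cite{KS,KS2}, and Deligne's conjecture for them is due to Kufner \cite{Kufner}. We do not reprove these results. They rest on an equivariant coherent cohomology class, whose explicit representatives in \cite{KS} and \cite{Du} are non-holomorphic currents given by Eisenstein series. Finite formulas of Sczech--Colmez type were known, as far as we are aware, only for $d=1$; see \cite{Colmez,BCG,Florez}. For $g=1$, Theorem \ref{T2} is the expansion of \cite[Theorem 1]{BK} at non-zero torsion points. For $g\geq2$ our function is not canonical, since it depends on the curve. The same is true of Shintani's generating functions for totally real fields \cite{BHYY}.

Several ingredients come from earlier work. The form \eqref{eta} is a Szeg\H{o} kernel \cite{Fay}. The determinant identity behind the cocycle relation is the one used by Sczech \cite{Sczech}. Cocycles built from exterior products of functions of one variable appear in \cite{SV,Xu,BCG2}. Lemma \ref{degree} is a smooth version of the signed fundamental domains of \cite{DF,CDG}. Frobenius congruences were used in \cite{BSY} to compare constant terms with linear recurrences.

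\subsection{Notation and conventions}
We let $\N=\{0,1,\dots\}$ and use multi-index notation, so that $x^\one=x_1\cdots x_g$ and $|x^\one|^2=N_{L/\Q}(x)$ for $x\in L$. Derivatives $\partial_l$, $\partial_z$, $\partial_w$ are holomorphic derivatives. Volumes are taken for Lebesgue measure, so $\vol(A)\vol(B)=\pi^{2g}$. Hermitian forms are linear in the first variable. A theta function on $\C^h$ is \emph{reduced} if, for some semicharacter $\varepsilon$,
$$\vartheta(v+\ell)=\varepsilon(\ell)\,e^{\pi H(v,\ell)+\pi H(\ell,\ell)/2}\,\vartheta(v)\qquad(\ell\in\Lambda_J).$$
Subsets of $A$ and $B$ are identified with their preimages in $V$. An empty sum of curves is $\{0\}$.

\section{Kronecker forms and Fourier series}

In this section and the next, $A$ is any abelian variety and a Kronecker datum is fixed.

\subsection{The Kronecker form}
For $\lambda\in\Lambda$ and $\ell\in\Lambda_J$ we have $I\ell\in\Lambda^\vee$, so $\mathrm{Im}\,H(\iota^\vee\lambda,\ell)$ is an integer. Since $H$ is unimodular, $\iota^\vee\Lambda\subset\Lambda_J$. The same computation shows that $\iota^\vee:A\to J$ is injective when $I\Lambda_J=\Lambda^\vee$.

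\begin{lemma}\label{Leta}
Suppose $\vartheta(\iota^\vee z)\neq0$. Then $\eta=\eta(\cdot,z)$ is a single-valued $(1,0)$-form on $C$. Away from $o$ it is smooth and satisfies $d\eta=-(z\cdot d\bar\iota)\wedge\eta$. In a local coordinate $y$ at $o$ it equals $(y^{-1}+O(1))\,dy$. Moreover
\begin{equation}\label{etaper}
\eta(P,z+\lambda)=\langle\lambda,\iota(P)\rangle^{-1}\eta(P,z)\qquad(\lambda\in\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $\xi(P)$ by $\xi(P)+\ell$ multiplies the theta quotient in \eqref{eta} by $e^{\pi H(\iota^\vee z,\ell)}=e^{z\cdot\ov{I\ell}}$. The exponential factor cancels this. Replacing $z$ by $z+\lambda$ multiplies the quotient by $e^{\pi H(\xi(P),\iota^\vee\lambda)}=e^{\bar\lambda\cdot\iota(P)}$, which gives \eqref{etaper}.

The function $\vartheta(\xi(P)-\xi(P'))$ vanishes on the diagonal of $C\times C$. Its derivative in $P$ along the diagonal is $\omega\neq0$. By \cite[II, Lemma 3.4]{Mumford}, its divisor is therefore the sum of the diagonal, $D_1\times C$ and $C\times D_2$, for effective divisors $D_1,D_2$. Hence $\operatorname{div}\omega=D_1+D_2$. As $\omega(o)\neq0$ we may put $P'=o$, and $\vartheta\circ\xi$ has divisor $o+D_1$. So $\omega/(\vartheta\circ\xi)$ has poles only above $o$. They are simple, and the residue at the chosen point above $o$ is $1$ by the definition of $\omega$. The remaining assertions follow.
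\end{proof}

\subsection{Multipliers}
A \emph{multiplier} is a $\C^g$-valued function $t$ on a subset of $V$ such that $x\cdot t(x)=1$. If $t$ is a multiplier and $\gamma\in\Gamma$, then so is $t^\gamma(x)={}^t\gamma\,t(\gamma x)$. From now on $t$ denotes
$$t(x)=\frac1{2\pi i}\int_Cd\bar\iota\wedge\eta(\cdot,x).$$
The integral converges and is holomorphic where $\vartheta(\iota^\vee x)\neq0$. By Lemma \ref{Leta} and Stokes' theorem on the complement of a small disc around $o$,
$$\int_C(x\cdot d\bar\iota)\wedge\eta(\cdot,x)=2\pi i.$$
Thus $t$ is a multiplier. By \eqref{etaper}, for $\lambda\in\Lambda$,
\begin{equation}\label{tfour}
t^\gamma(z+\lambda)=\frac1{2\pi i}\int_C\langle\lambda,\gamma^*\iota(P)\rangle^{-1}\ \ov{\gamma^*d\iota(P)}\wedge\eta(P,\gamma z).
\end{equation}

\subsection{Fourier series}
For a function $f$ of polynomial growth on $z+\Lambda$, define a distribution in $w$ by
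$$\cZ f(z,w)=\sum_{x\in z+\Lambda}f(x)\langle x,w\rangle.$$
Then $\langle z,w\rangle^{-1}\cZ f(z,w)$ is the distribution on $B$ with Fourier coefficients $f(z+\lambda)$. Products of functions therefore correspond to convolutions on $B$. Term by term one checks that
\begin{gather}
\cZ(\bar x_lf)=-\partial_{w_l}\cZ f,\qquad\cZ(x_lf)=\partial_{\bar w_l}\cZ f,\qquad\cZ(\partial_lf)=(\partial_{z_l}-\bar w_l)\cZ f,\label{rules}\\
\cZ f(z+\lambda,w+\mu)=\langle z,\mu\rangle\cZ f(z,w),\qquad\cZ(f\circ\gamma)(z,w)=\cZ f(\gamma z,(\gamma^*)^{-1}w).\label{rules2}
\end{gather}
We use the third rule only when $f$ and its derivatives are bounded on $z+\Lambda$, locally uniformly in $z$.

\begin{lemma}\label{Lsupp}
Let $z\notin\Lambda$.
\begin{enumerate}
\item Let $f$ be smooth and positively homogeneous on $V\smallsetminus\{0\}$. Then $\cZ f(z,\cdot)$ is smooth outside $\Lambda^\vee$. If $f_s$ is such a function of degree $m_0+m_1s$, depending holomorphically on $s\in\C$, then $\cZ f_s(z,w)$ is entire in $s$ for $w\notin\Lambda^\vee$.
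\item Let $f_1,\dots,f_r$ be holomorphic derivatives of components of $t^{\gamma_1},\dots,t^{\gamma_r}$, and suppose that no $\vartheta(\iota^\vee\gamma_iz)$ vanishes. Put $Y=\gamma_1^*\iota(C)+\dots+\gamma_r^*\iota(C)$. Then $\cZ(f_1\cdots f_r)(z,\cdot)$ is supported on $Y$. For $f$ as in \textup{(1)}, $\cZ(ff_1\cdots f_r)(z,\cdot)$ is smooth outside $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\lambda\in\Lambda$ put $\nabla f(x)=f(x)-f(x-\lambda)$. Then
$$(1-\langle\lambda,w\rangle)^M\cZ f=\cZ(\nabla^Mf).$$
If $f$ has degree $m$, then $\nabla^Mf(x)=O(|x|^{\mathrm{Re}(m)-M})$ at infinity, locally uniformly in $s$. For $M$ large the right-hand side converges absolutely, with any given number of derivatives in $w$. For $w\notin\Lambda^\vee$ we can choose $\lambda$ with $\langle\lambda,w\rangle\neq1$.

(2) The derivatives in $z$ of $\eta(P,z)$ are integrable on $C$. By \eqref{tfour}, the numbers $f_i(z+\lambda)$ are thus the Fourier coefficients of a finite measure on $\gamma_i^*\iota(C)$. Both the support and the singular support of a convolution lie in the sum of those of the factors.
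\end{proof}

\subsection{Example: elliptic curves}
If $C$ has genus one, then $d\bar\iota$ is a constant vector $v$ times a scalar form. So $t(x)$ is proportional to $v$, and hence $t(x)=v/(x\cdot v)$. The determinants considered below are then Sczech's rational functions $\det(v_1,\dots,v_g)/\prod(x\cdot v_i)$. In this case $s$ is a homomorphism, and \eqref{ded} is a sum of products of functions \eqref{kron} over a coset of its kernel.

\section{Eisenstein cocycle}

\subsection{Determinants of multipliers}
Write $[t_1,\dots,t_g]$ for the determinant of the matrix whose columns are the multipliers $t_1,\dots,t_g$.

\begin{lemma}\label{Ldet}
\begin{enumerate}
\item $\sum_{i=0}^g(-1)^i[t_0,\dots,\widehat{t_i},\dots,t_g]=0$.
\item $[t_1^\gamma,\dots,t_g^\gamma]=\det\gamma\cdot[t_1,\dots,t_g]\circ\gamma$.
\item Each $x_l\,[t_1,\dots,t_g]$ is a signed sum of minors of size $g-1$.
\end{enumerate}
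\end{lemma}

\begin{proof}
The square matrix with columns $\binom{1}{t_i}$, $0\leq i\leq g$, is singular, because its first row is a combination of the others with coefficients $x_l$. Expansion along this row gives (1), and (2) is clear. For (3), the matrix $M=(t_1|\cdots|t_g)$ satisfies ${}^tx\,M={}^t\one$; multiply on the right by the adjugate of $M$.
\end{proof}

\subsection{Summation and the cocycle property}

\begin{proposition}\label{Psum}
Let $f=[t^{\gamma_1},\dots,t^{\gamma_g}]$. If no $\vartheta(\iota^\vee\gamma_iz)$ vanishes, then $D(\gamma_1,\dots,\gamma_g)(z,\cdot)$ is locally integrable and
$$\cZ f(z,w)=e^{-\bar z\cdot w}\,D(\gamma_1,\dots,\gamma_g)(z,w).$$
\end{proposition}

\begin{proof}
In local coordinates $y_i$ write $\eta(P_i,\gamma_iz)=\eta_i\,dy_i$, and let $\Delta$ be the Jacobian determinant of $s$. We have $d\bar y_i\wedge dy_i=2i\,dA_i$, with $dA_i$ the area element. So \eqref{tfour} and multilinearity give
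$$f(z+\lambda)=\pi^{-g}\int_{C^g}\langle\lambda,s(P)\rangle^{-1}\,\ov\Delta\,\eta_1\cdots\eta_g\,dA_1\cdots dA_g.$$
If $s$ is not surjective, then $\Delta=0$ and both sides of the formula vanish. Otherwise Lebesgue measure $dw$ on $B$ pulls back to $|\Delta|^2dA_1\cdots dA_g$, whence
$$f(z+\lambda)=\pi^{-g}\int_B\langle\lambda,w\rangle^{-1}\sum_{s(P)=w}\frac{\eta_1\cdots\eta_g}{\Delta}\ dw,$$
with an integrable integrand. Fourier inversion and $\vol(B)=\pi^{2g}/\vol(A)$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The exponentials in a term of \eqref{ded} combine to $e^{z\cdot\bar\mu}$, where $\mu=w-\sum\gamma_i^*\iota(P_i)\in\Lambda^\vee$ is locally constant. So $D\,dw_1\wedge\dots\wedge dw_g$ is the trace of a meromorphic relative form along a proper generically finite map, and is meromorphic. The transformation law, the equivariance and the cocycle relation follow from Proposition \ref{Psum}, \eqref{rules2} and Lemma \ref{Ldet}(1),(2).

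On the set where no $\vartheta(\iota^\vee\gamma_iz)$ vanishes, $z\mapsto D(z,\cdot)$ is a holomorphic map to $L^1_{\mathrm{loc}}(V)$. By \eqref{rules} we have $\partial_{\bar w_l}D=e^{\bar z\cdot w}\cZ(x_lf)$. By Lemmas \ref{Ldet}(3) and \ref{Lsupp}(2), this is supported on the sums of $g-1$ of the curves $\gamma_i^*\iota(C)$. Off these sums $D$ satisfies all the Cauchy--Riemann equations as a distribution, so it is holomorphic.
\end{proof}

\section{Eisenstein cocycle and critical values of Hecke $L$-series}

We return to the setting of \S\ref{ss:L}. For $u\in U$ and any weight we have $u^\one=1$ and $u^a=\bar u^b$. Let $S$ be the set of products $\prod u_i^{\epsilon_i}$ with $\epsilon_i\in\{0,1\}$. Given a Kronecker datum, put
$$\Sigma_A=\bigcup_{u\in S}\{z:\vartheta(\iota^\vee uz)=0\},\qquad\Sigma_B=\bigcup_{\gamma_1,\dots,\gamma_{g-1}\in S}\bigl(\bar\gamma_1\iota(C)+\dots+\bar\gamma_{g-1}\iota(C)\bigr).$$
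Both sets contain $0$. By Theorem \ref{T1}, $\Theta$ is holomorphic at $(z,w)$ when $z\notin\Sigma_A$ and $w\notin\Sigma_B$.

\subsection{A fundamental domain for the units}
Consider the chain
$$Z=\sum_{\sigma\in\mathfrak S_{g-1}}\sgn(\sigma)\,(1,u_{\sigma(1)},\dots,u_{\sigma(1)}\cdots u_{\sigma(g-1)}).$$
It is the standard triangulation of a cube with vertex set $S$. For $g\geq2$ its boundary is
\begin{equation}\label{bdry}
\partial Z=\sum_{i=1}^{g-1}(-1)^{i-1}(Z_iu_i-Z_i),
\end{equation}
where $Z_i$ is formed in the same way with $u_i$ omitted. For a multiplier $t'$, let $f_{t'}$ be the value on $Z$ of $(\gamma_1,\dots,\gamma_g)\mapsto[t'^{\gamma_1},\dots,t'^{\gamma_g}]$. Thus $\cZ f_t=e^{-\bar z\cdot w}\Theta$.

We shall compare $t$ with a multiplier adapted to $U$. Choose smooth functions $\rho_1,\dots,\rho_g\geq0$ on $V\smallsetminus\{0\}$, homogeneous of degree $0$, with $\sum\rho_l=1$ and with $\rho_l(x)=0$ when $|x_l|^2\leq|x|^2/2g$. Then $r(x)=(\rho_l(x)/x_l)_l$ is a smooth multiplier on $V\smallsetminus\{0\}$, and $r^u(x)=(\rho_l(ux)/x_l)_l$. Hence $f_r=W/x^\one$, where $\rho=(\rho_l)_l$ and
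$$W(x)=\sum_\sigma\sgn(\sigma)\det\bigl(\rho(x),\rho(u_{\sigma(1)}x),\dots,\rho(u_{\sigma(1)}\cdots u_{\sigma(g-1)}x)\bigr).$$

\begin{lemma}\label{degree}
The function $W$ vanishes in a conical neighbourhood of each coordinate hyperplane. On $(\C^\times)^g$ the sum $\sum_{u\in U}W(ux)$ is locally finite and equal to $1$.
\end{lemma}

\begin{proof}
The case $g=1$ is trivial. If $|x_l|/|x|$ is small, the $l$-th row of each determinant vanishes. This gives the first claim, and local finiteness then follows from Dirichlet's unit theorem.

Let $\mathsf T=\{p\in\R_{\geq0}^g:\sum p_l=1\}$. Orient it and normalise its measure so that $\det(p_1,\dots,p_g)$ is the signed volume of the simplex with vertices $p_i$; then $\mathsf T$ has volume $1$. Fix $x$. Let $F_1:\R^{g-1}\to\mathsf T$ be affine on each simplex of the standard triangulation of the unit cubes, with $F_1(n)=\rho(u_1^{n_1}\cdots u_{g-1}^{n_{g-1}}x)$ at integer points. The sum in the lemma is the total signed volume of $F_1$.

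Let $F_0(y)\in\mathsf T$ be the point proportional to $(|x_l|^2\prod_i|\tau_lu_i|^{2y_i})_l$. This is a diffeomorphism onto the interior of $\mathsf T$. It preserves orientation, since $\det(F_0,\partial F_0/\partial y_1,\dots,\partial F_0/\partial y_{g-1})$ has the sign of \eqref{orient}. If $|y|$ is large, some coordinate of $F_0$ is less than $1/2g$ on a whole unit cube containing $y$. The same coordinate of $F_1(y)$ is then $0$.

It follows that $F_1$ has a well-defined degree over the interior of $\mathsf T$. It also follows that, outside a ball, the linear homotopy from $F_0$ to $F_1$ avoids the barycentre. So the degree is $1$, and so is the signed volume.
\end{proof}

\subsection{Deforming the multiplier}

\begin{lemma}\label{prism}
We have $f_t-f_r=\sum_{i=1}^{g-1}(h_i\circ u_i-h_i)$. Each $h_i$ is a signed sum of determinants whose columns are among the $r^u$ and $t^u$ with $u\in S$, at most $g-1$ of them being of the form $t^u$.
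\end{lemma}

\begin{proof}
For $g=1$ we have $t=r$. For $g\geq2$ define
$$\Pi(\gamma_1,\dots,\gamma_{g-1})=\sum_{j=1}^{g-1}(-1)^{j-1}[r^{\gamma_1},\dots,r^{\gamma_j},t^{\gamma_j},\dots,t^{\gamma_{g-1}}].$$
By Lemma \ref{Ldet}(1), the determinant vanishes on the boundary of any $(g+1)$-tuple of multipliers. The usual prism identity therefore gives $f_t-f_r=\Pi(\partial Z)$. By Lemma \ref{Ldet}(2) and $u_i^\one=1$, we have $\Pi(Z_iu_i)=\Pi(Z_i)\circ u_i$. In view of \eqref{bdry} we take $h_i=(-1)^{i-1}\Pi(Z_i)$.
\end{proof}

\subsection{Evaluation}
The next statement holds for every Kronecker datum.

\begin{theorem}\label{Teval}
Let $\varphi=\sum_ic_i\varphi_{z_i,w_i}$ be $U$-invariant, with $z_i\notin\Sigma_A$ and $w_i\notin\Sigma_B$. Then $\zeta^{a,b}(\varphi,0)=\sum_ic_i\Theta^{a,b}(z_i,w_i)$ for every weight $(a,b)$.
\end{theorem}

\begin{proof}
Let $\cD$ be the operator $f\mapsto\bar x^b\partial^af$. It commutes with $f\mapsto f\circ u$ for $u\in U$, because $u^a=\bar u^b$. Whenever each $\cZ(\cD f)(z_i,\cdot)$ is smooth near $w_i$, put
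$$R(f)=\sum_ic_i\,\cZ(\cD f)(z_i,w_i).$$

We have $\varphi_{z+\lambda,w+\mu}=\langle z,\mu\rangle\varphi_{z,w}$, which is the rule \eqref{rules2} for $\cZ$. The functions $\varphi_{z,w}$ attached to distinct points of $A\times B$ are linearly independent. So we may assume that the points $(z_i,w_i)$ are distinct in $A\times B$ and that $c_i\neq0$, and $R$ depends only on $\varphi$. Next, $\varphi_{z,w}(u^{-1}x)=\varphi_{uz,\bar u^{-1}w}(x)$. The invariance of $\varphi$ thus shows that $U$ permutes the points $(z_i,w_i)$, and by \eqref{rules2} that
$$R(f\circ u)=R(f)\qquad(u\in U).$$
By the Leibniz rule and Lemma \ref{Lsupp}, $R$ is defined on the functions $h_i$ of Lemma \ref{prism} and on $f_r$. Hence $R(f_t)=R(f_r)$. We compute the two sides.

By \eqref{rules} and Proposition \ref{Psum},
$$\cZ(\cD f_t)=(-\partial_w)^b(\partial_z-\bar w)^a\bigl(e^{-\bar z\cdot w}\Theta\bigr).$$
At $(z_i,w_i)$ this equals $(-1)^{|b|}\partial_z^a\partial_w^b\Theta_{z_i,w_i}(0,0)$. So $R(f_t)=(-1)^{|a|}a!\sum_ic_i\Theta^{a,b}(z_i,w_i)$.

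Now put $f_s=W(x)\,x^{-\one}|x^\one|^{-2s}$, which is $f_r$ at $s=0$. By Lemma \ref{degree} it is smooth and homogeneous on $V\smallsetminus\{0\}$. So $R(f_s)$ is entire by Lemma \ref{Lsupp}(1). For $\mathrm{Re}(s)\gg0$ the series converge absolutely, and Lemma \ref{degree} gives
\begin{align*}
R(f_s)&=\sum_{x\in U\backslash L^\times}\varphi(x)\,\cD\Bigl(\sum_{u\in U}f_s\circ u\Bigr)(x)=\sum_{x\in U\backslash L^\times}\varphi(x)\,\cD\bigl(x^{-\one}|x^\one|^{-2s}\bigr)\\
&=(-1)^{|a|}\prod_{l=1}^g(s+1)(s+2)\cdots(s+a_l)\cdot\zeta^{a,b}(\varphi,s).
\end{align*}
At $s=0$ we obtain $R(f_r)=(-1)^{|a|}a!\,\zeta^{a,b}(\varphi,0)$.
\end{proof}

\subsection{Choice of the curve}
It remains to find one datum for which $\Sigma_A$ and $\Sigma_B$ miss all non-zero torsion points. These are infinitely many conditions, and we use the following lemma to meet them over $\ov\Q$.

\begin{lemma}\label{avoid}
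Let $F\subset\ov\Q$ be a field with $[\ov\Q:F]=\infty$. Let $T$ and $Y$ be $F$-varieties, with $T$ geometrically irreducible, and let $\mathcal B\subset T\times Y$ be constructible over $F$. Then some point of $T(\ov\Q)$ lies outside every fibre $\mathcal B_y$, $y\in Y(F)$, that is not Zariski dense.
\end{lemma}

\begin{proof}
Shrink $T$ and push $\mathcal B$ forward by a Noether normalisation, to reduce to $T=\mathbb A^M$. We may also assume $Y$ affine. Now $\mathcal B$ is a finite union of sets $\{f_1=\dots=f_e=0,\ f_0\neq0\}$ with $f_i$ defined over $F$. A non-dense fibre over $Y(F)$ is therefore contained in a hypersurface defined over $F$, of degree at most some $n_0$ independent of $y$. Choose algebraic numbers $y_1,\dots,y_M$ with $y_i$ of degree greater than $n_0$ over $F(y_1,\dots,y_{i-1})$. No such hypersurface contains $(y_1,\dots,y_M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
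By Theorem \ref{Teval}, it suffices to find a datum over $\ov\Q$ such that $\Sigma_A$ and $\Sigma_B$ contain no non-zero torsion point, and such that $s$ is \'etale above these points for all $\gamma_1,\dots,\gamma_g\in S$. For $g=1$ take $C=B$. Let $g\geq2$.

By the theory of complex multiplication, $A$, $B$, their endomorphisms and all their torsion points are defined over an abelian extension $F$ of a number field. Such a field satisfies $[\ov\Q:F]=\infty$. After a finite extension of $F$, choose a very ample line bundle on $B$ whose sections separate $1$-jets at any $g+1$ distinct points. Let $T$ be the space of $(g-1)$-tuples of sections vanishing at $0$. By the theorems of Bertini and Lefschetz, the points of a dense open subset $T^0$ cut out smooth connected curves $C\ni0$ with $\pi_1(C)\to\pi_1(B)$ surjective. We take $o=0$ and let $\iota$ be the inclusion.

Fix $w\in B\smallsetminus\{0\}$. Call a point of $T^0$ \emph{bad for $w$} if there are $\gamma_i\in S$ and $P_1,\dots,P_g\in C$ with $\sum\bar\gamma_iP_i=w$ such that one of the following holds:
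\begin{enumerate}
\item[(i)] the number $e$ of distinct non-zero points among the $P_i$ is less than $g$;
\item[(ii)] $e=g$, and the tangent lines $\bar\gamma_iT_{P_i}C$ do not span $V$.
\end{enumerate}
The distinct non-zero points $P'_1,\dots,P'_e$ satisfy one of finitely many equations $\sum\bar\delta_jP'_j=w$ with $\delta_j\in\cO_L$. Some $\delta_j$ is non-zero, and is an isogeny because $L$ is a field. So $(P'_j)$ varies in dimension at most $(e-1)g$. Passing through given $P'_1,\dots,P'_e$ imposes $e(g-1)$ independent linear conditions on $T$. Case (i) therefore has codimension at least $e(g-1)-(e-1)g=g-e>0$. For $e=g$ the differentials of the sections at the $P'_j$ can be prescribed freely, so (ii) imposes one further condition and also has positive codimension.

By Lemma \ref{avoid}, some $C$ over $\ov\Q$ is bad for no non-zero torsion point. Such a point $w$ is not in $\Sigma_B$, since otherwise (i) would hold with $P_g=0$. By the failure of (ii), $s$ is \'etale above $w$.

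Finally we choose $\vartheta$. Let $\mathcal T\subset J$ be a theta divisor over $\ov\Q$. It is irreducible and, being a principal polarisation, is stable under no non-zero translation. For $v\in\mathcal T$ let $\vartheta$ have divisor $\mathcal T-v$. The condition $\omega(o)\neq0$ holds for $v$ in a dense open subset; otherwise a non-zero constant vector field would be everywhere tangent to $\mathcal T$. As $I\Lambda_J=\Lambda^\vee$, the map $\iota^\vee:A\to J$ is injective. So for $z\neq0$ in $A$ the set $\{v\in\mathcal T:v+\iota^\vee z\in\mathcal T\}$ is a proper closed subset. Lemma \ref{avoid}, applied over a finite extension of $F$, provides $v$ with $\omega(o)\neq0$ and $\vartheta(\iota^\vee z)\neq0$ for all non-zero torsion points $z$. Since $S$ permutes these points, none lies in $\Sigma_A$.
\end{proof}

\subsection{Smoothing}
\begin{proof}[Proof of Corollary \ref{C}]
For $z_0\in\operatorname{supp}\varphi$ we have $cz_0\in z_0+\Lambda$. Orthogonality of the characters of $\Lambda/c\Lambda$ gives
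$$N_{L/\Q}(c)\,\varphi(x/c)-\varphi(x)=\sum_{z_0\in L/\Lambda}\varphi(z_0)\sum_{0\neq w_0\in\bar c^{-1}\Lambda^\vee/\Lambda^\vee}\langle cz_0,w_0\rangle^{-1}\varphi_{z_0,w_0}(x).$$
This function is $U$-invariant, and only points $z_0\notin\Lambda$ occur. Apply Theorem \ref{T2}(2), together with
\begin{equation}\label{hom}
\zeta^{a,b}(\varphi(\cdot/c),0)=\bar c^{\,b}c^{-a-\one}\zeta^{a,b}(\varphi,0)\qquad(c\in L^\times)
\end{equation}
and $N_{L/\Q}(c)=c^\one\bar c^\one$. This proves the formula. The factor $\bar c^{\,b+\one}c^{-a}-1$ is non-zero for suitable $c$, because congruence classes are Zariski dense in $L\otimes_\Q\R$.

Write $\chi((x))=\chi_{\mathfrak f}(x)\bar x^b/x^{a+\one}$, with $\chi_{\mathfrak f}$ a character modulo the conductor, extended by zero. If $\mathfrak a_j$ are representatives of the ideal classes prime to the conductor, then
$$L(\chi,0)=[\cO_L^\times:U]^{-1}\sum_j\chi(\mathfrak a_j)\,\zeta^{a,b}(\chi_{\mathfrak f}1_{\mathfrak a_j^{-1}},0).$$
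These test functions are $U$-invariant, and by \eqref{hom} we may rescale them to be $\Lambda$-periodic. After subtracting a multiple of $1_\Lambda$ they vanish at $0$. The function $1_\Lambda$ is treated by
$$(c^{a+\one}\bar c^{-b}-1)\,\zeta^{a,b}(1_\Lambda,0)=\zeta^{a,b}(1_{c^{-1}\Lambda}-1_\Lambda,0),$$
with $c\in\cO_L$ chosen so that the first factor is non-zero.
\end{proof}

\section{Products of Kronecker--Eisenstein series}

We now prove Theorem \ref{T3}. Modulo suitable primes, $L$-values are sums of geometric sequences, whereas the sums \eqref{Kseq} are made of constant terms of powers of Laurent polynomials. Frobenius separates these two kinds of sequences.

\subsection{Congruences}
Call a sequence $\N\to\ov\F_p$ \emph{split} if it is a finite linear combination of sequences $m\mapsto y^m$ with $y\in\ov\F_p$, where $0^0=1$. Products of split sequences are split, and so are periodic sequences of period prime to $p$.

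\begin{proposition}\label{cong}
Consider finitely many sequences $e_L(\varphi,\cdot)$ and $e_k(\psi,\cdot)$, with test functions vanishing at $0$. Let $R_0\subset\C$ be a finitely generated ring. There are a finitely generated ring $R$ with $R_0\subset R\subset\C$ and a maximal ideal $\fm$ of $R$ such that all these sequences take values in $R_\fm$ and are split modulo $\fm$.
\end{proposition}

\begin{proof}
Let $E\subset\C$ be the Galois closure of $L$. Let $\mathfrak q$ be a prime of $E$ above a large rational prime that splits completely. Consider one of the sequences, say $e=e_L(\varphi,\cdot)$; those attached to $k$ are the case $N=1$. Choose $\Lambda$ so that $\varphi$ is $\Lambda$-periodic. The $2g$ embeddings of $L$ pull $\mathfrak q$ back to distinct primes. By the Chinese remainder theorem we can therefore choose $c$ as in Corollary \ref{C} such that $\alpha=c^\one$ satisfies
$$v_{\mathfrak q}(\alpha)=0,\qquad v_{\mathfrak q}(\bar\alpha)=1.$$
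The corollary gives
\begin{equation}\label{G}
(\bar\alpha\alpha^{-m}-1)\,e(m)=(-1)^{gm}(\partial_1\cdots\partial_g)^mG(0)\qquad(m\geq0),
\end{equation}
where $G$ is a linear combination of functions $\Theta_{z_0,w_0}(z,0)$. Translation of $z$ by $\lambda\in\Lambda$ multiplies such a function by the root of unity $\langle\lambda,w_0\rangle^{-1}$. So $G$ is a rational function, regular at $0$, on $A'=V/\nu\Lambda$ for some integer $\nu\geq1$.

Choose $R$ containing $R_0$, $\cO_E$ and all the $\alpha^{-1}$. Enlarge it so that each $A'$ extends to an abelian scheme over $R$, together with its endomorphisms and the invariant vector fields $\partial_l$, and so that each $G$ is regular along the zero section. By Kummer theory and Chebotarev's theorem, there are infinitely many primes $\mathfrak p$ of $E$, above completely split primes $p$, at which the quadratic symbol of each of the numbers $\alpha,\bar\alpha$ equals $(-1)^{v_{\mathfrak q}}$. All but finitely many of them lie under a maximal ideal $\fm$ of $R$. Fix such an $\fm$.

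Modulo $\mathfrak p$, the number $\alpha$ is a square and $\bar\alpha$ is not. So $\bar\alpha\alpha^{-m}-1$ is always a unit in $R_\fm$. Its inverse has period dividing $p-1$ modulo $\fm$, and is split.

Since $p$ splits completely in $L$, the $p$-divisible group of $A'$ modulo $\fm$ is a product of groups of height one. The reduction is thus ordinary, and over $\ov\F_p$ its Lie algebra has a basis of commuting derivations with $D_l^p=D_l$. The algebra they generate is a product of copies of $\ov\F_p$. Hence $\partial_1\cdots\partial_g$ is annihilated by a polynomial with simple roots, and the right-hand side of \eqref{G} is split modulo $\fm$.
\end{proof}

\subsection{Constant terms}
Fix $\beta\in(L^\times)^r$ and put $s_n(Y)=\sum_mc(\beta;n,m)Y^m$. Consider the torus
$$\mathbb T=\Bigl\{(v_{j\sigma})_{1\leq j\leq r,\ \sigma\in\Phi_k}:\ \prod_\sigma v_{j\sigma}=1\text{ for all }j\Bigr\}.$$
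Given $Y$, choose $y_j$ with $y_j^d=Y_j$ and define
$$F_Y(v)=\prod_{\sigma\in\Phi_k}Q_\sigma(y_1v_{1\sigma},\dots,y_rv_{r\sigma}).$$
A monomial $\prod v_{j\sigma}^{m_{j\sigma}}$ is trivial on $\mathbb T$ exactly when $m_{j\sigma}$ is independent of $\sigma$. Therefore, in any characteristic,
\begin{equation}\label{CT}
s_n(Y)=\text{the constant term of }F_Y^n\text{ on }\mathbb T.
\end{equation}
If $Y_j$ is the only non-zero coordinate, then $s_n(Y)=(\beta_j^\one Y_j^N)^n$.

\begin{lemma}\label{DvdK}
Let $d\geq2$. If $Y\in\C^r$ satisfies $s_n(Y)=s_1(Y)^n$ for all $n\geq1$, then at most one $Y_j$ is non-zero.
\end{lemma}

\begin{proof}
Discard the indices with $Y_j=0$, and suppose that $r\geq2$ remain. Put $x=s_1(Y)$. By \eqref{CT}, all positive powers of $F_Y-x$ have constant term zero. The theorem of Duistermaat and van der Kallen \cite{DvdK} states that for a complex Laurent polynomial with this property, $0$ is not in the convex hull of the exponents. So there is a cocharacter $\nu=(\nu_{j\sigma})$ of $\mathbb T$ with $F_Y(\nu(\epsilon)v)\to x$ as $\epsilon\to0$, for all $v$.

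Since $d\geq2$, each projection $v\mapsto(v_{j\sigma})_j$ maps $\mathbb T$ onto $(\C^\times)^r$. For any cocharacter $\nu$ and general $v$, the order in $\epsilon$ of $F_Y(\nu(\epsilon)v)$ is thus
$$N\sum_\sigma\min_j\nu_{j\sigma}.$$
As $\sum_\sigma\nu_{j\sigma}=0$ for each $j$, this is negative unless $\nu_{j\sigma}$ is independent of $j$. The cocharacter found above is therefore of this special kind. It then fixes $F_Y$, so $F_Y=x$ is constant. But since $r,d\geq2$, there are cocharacters for which $\nu_{j\sigma}$ depends on $j$, and $F_Y$ has a pole along them. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Let $\mathsf e\in\mathcal E$, and suppose that for all large $n$
\begin{equation}\label{hyp}
\mathsf e(n)=\sum_ic_i\,\delta_i^n\,K(\beta_i,\psi_i;n).
\end{equation}
Write $s_{i,n}$ for the polynomials attached to $\beta_i$, and put
$$\mathsf b_{ij}(n)=(\delta_i\beta_{ij}^\one)^n\,e_k(\psi_{ij},Nn).$$
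We claim that, as a sequence indexed by $n\geq1$, $\mathsf e$ lies in the $\C$-span of the $\mathsf b_{ij}$.

Suppose not. Choose a basis of this span among the $\mathsf b_{ij}$, and a non-zero maximal minor of the matrix of values of $\mathsf e$ and this basis. Let $R_0$ contain the following finitely many numbers:
\begin{itemize}
\item the inverse of this minor, and the coordinates of all the $\mathsf b_{ij}$ in the basis;
\item the coefficients on both sides of \eqref{hyp}, the numbers $\delta^{\pm1}$ occurring there, and the $\tau_l(\beta_{ij})$;
\item for all $i$ and $j\neq j'$, the coefficients of an identity expressing a power of $Y_jY_{j'}$ as an element of the ideal $(s_{i,n}-s_{i,1}^n:n\geq1)$ of $\C[Y]$.
\end{itemize}
The last identities exist by Lemma \ref{DvdK} and the Nullstellensatz. Take $R$ and $\fm$ as in Proposition \ref{cong} and reduce modulo $\fm$. The conclusion of Lemma \ref{DvdK} remains true over $\ov\F_p$, and $\mathsf e$ remains outside the span of the $\mathsf b_{ij}$.

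Write $\mathsf e(n)=\sum_x\mu(x)x^n$ and $e_k(\psi_{ij},m)=\sum_y\mu_{ij}(y)y^m$, with finite sums over $\ov\F_p$. Then \eqref{hyp} becomes
\begin{equation}\label{modp}
\sum_x\mu(x)x^n=\sum_{i,Y}\mu_i(Y)\,\delta_i^ns_{i,n}(Y),\qquad\mu_i(Y)=c_i\prod_j\mu_{ij}(Y_j).
\end{equation}
Let $\F_q$ contain all the $x$, the $\delta_i$, and the coefficients of the Laurent polynomials $F_Y$ that occur. For a power $q'$ of $q$ we have $F_Y^{q'}(v)=F_Y(v^{q'})$. Let $n_1,\dots,n_e$ be positive integers, and let $n=q_1n_1+\dots+q_en_e$ with $q_1\ll q_2\ll\cdots$ large powers of $q$. By \eqref{CT}, $s_{i,n}(Y)$ is the product of the $s_{i,n_\kappa}(Y)$. So \eqref{modp} yields
$$\sum_x\mu(x)\prod_{\kappa=1}^ex^{n_\kappa}=\sum_{i,Y}\mu_i(Y)\prod_{\kappa=1}^e\delta_i^{n_\kappa}s_{i,n_\kappa}(Y)$$
for all $e\geq1$ and all positive $n_1,\dots,n_e$.

This is a linear relation among multiplicative maps from the free commutative semigroup on $\{1,2,\dots\}$ to $\ov\F_p$. Distinct non-zero multiplicative maps are linearly independent. Hence the terms for which $(s_{i,n}(Y))_{n\geq1}$ is not a sequence of the form $(x^n)_{n\geq1}$ cancel among themselves. By Lemma \ref{DvdK}, the other terms are those where at most one $Y_j$ is non-zero. Taking $e=1$ we find, for all $n\geq1$,
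$$\mathsf e(n)=\sum_{i,j}c_i\Bigl(\prod_{j'\neq j}\mu_{ij'}(0)\Bigr)\mathsf b_{ij}(n).$$
This contradicts the choice of $R_0$ and proves the claim.

We conclude by comparing growth rates. For $n\geq2$ all the series involved converge absolutely. So $\mathsf e(n)=n!^{\,g}Z_1(n)$, and the claim gives
\begin{equation}\label{growth}
Z_1(n)=\frac{(Nn)!^{\,d}}{n!^{\,Nd}}\,Z_2(n).
\end{equation}
Here each of $Z_1,Z_2$ is an absolutely convergent series $\sum_\nu a_\nu x_\nu^n$. After grouping terms, the $a_\nu$ are non-zero and the $x_\nu\in\C^\times$ are distinct, with only finitely many outside any disc around $0$. If such a series $Z$ is non-empty and $\varrho=\max|x_\nu|$, then
$$0<\limsup_n|Z(n)|\varrho^{-n}<\infty.$$

Suppose that $Z_1$ is non-empty. Then so is $Z_2$; call the two maxima $\varrho_1,\varrho_2$. By Stirling's formula, the quotient of factorials in \eqref{growth} is asymptotic to a constant times $N^{gn}n^{-d(N-1)/2}$. Taking $n$-th roots gives $\varrho_1=N^g\varrho_2$. Since $N\geq2$, it follows that $Z_1(n)\varrho_1^{-n}\to0$, a contradiction. So $Z_1$ is empty, and $\mathsf e(n)=0$ for $n\geq2$.\qed

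\end{document}
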